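\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ctop}{\mathcal{C}^{\mathrm{top}}}
\newcommand{\psitop}{\psi^{\mathrm{top}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\ord}{\operatorname{ord}}

\title{An infinite-rank summand of rationally slice knots}
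\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smoothly rationally slice knots that form a basis for a $\Z^\infty$ direct summand of both the smooth and the topological knot concordance groups. In particular, a rationally slice knot can have infinite order topologically, which answers a question of Hom, Kang, and Park. The examples are algebraically slice. They are detected by new integer-valued concordance homomorphisms built from twisted Alexander polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cC$ and $\Ctop$ be the \emph{smooth} and \emph{topological concordance groups} of oriented knots in $S^3$. Allowing concordances to lie in any rational homology $S^3\times I$ gives quotients $\cC_\Q$ and $\Ctop_\Q$, with projections
\[ \psi\colon \cC\to\cC_\Q \qquad\text{and}\qquad \psitop\colon \Ctop\to\Ctop_\Q. \]
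We call a knot \emph{rationally slice} if it lies in $\ker\psi$, that is, if it is the boundary of a smooth disk in some rational homology $4$-ball. Such a knot also lies in $\ker\psitop$.

The first non-slice example was the figure-eight knot, as Cochran deduced from work of Fintushel-Stern~\cite{FS}. Cha~\cite[Theorem 4.16]{Cha} found a subgroup $(\Z/2\Z)^\infty$ in both kernels, and Kawauchi~\cite{Kawauchi} proved that all strongly negative-amphichiral knots are rationally slice. Elements of infinite order were first found by Hom-Kang-Park-Stoffregen~\cite{HKPS}, who used involutive knot Floer homology to show that $\ker\psi$ has a $\Z^\infty$ subgroup. Further examples of infinite order appear in \cite{KP, DKMPS, KPT}, and Hom-Kang-Park~\cite{HKP} found a $\Z^\infty$ subgroup of $\ker\psi$ consisting of topologically slice knots.

These results on infinite order produce subgroups rather than summands, and all of them rely on smooth invariants. Hom-Kang-Park~\cite[Question 1.4]{HKP} asked whether $\ker\psitop$ has even one element of infinite order. We remove both limitations with a single family of knots.

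\begin{theorem}\label{thm:summand}
The group $\ker\psi$ has a subgroup isomorphic to $\Z^\infty$ which is a direct summand of $\cC$ and which maps isomorphically onto a direct summand of $\Ctop$. In particular, both $\ker\psi$ and $\ker\psitop$ have a $\Z^\infty$ direct summand.
\end{theorem}

The subgroup is explicit. Write $J_{2,p}$ for the $(2,p)$-cable of a knot $J$, where $2$ is the longitudinal winding, and $-J$ for the concordance inverse of $J$. With $E$ the figure-eight knot and $T_{2,p}$ the torus knot, a basis is given by
\[ K_p = E_{2,p}\mathbin{\#} -T_{2,p}, \qquad p \text{ an odd prime},\quad p\neq 5. \]
These knots are in fact \emph{strongly rationally slice}: the disk can be chosen so that a meridian generates the first homology of its complement modulo torsion.

Such knots lie in the kernel of Levine's homomorphism~\cite{Levine} to the algebraic concordance group $\mathcal{AC}$. In either category this kernel is non-trivial by Casson-Gordon~\cite{CG} and has infinite rank by Jiang~\cite{Jiang}. In the smooth category, Livingston~\cite{Livingston} split off a $\Z$ summand and Hom~\cite{Hom} a $\Z^\infty$ summand, both using knot Floer homology. As far as we know, no $\Z$ summand had been found in the topological category.

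\begin{corollary}\label{cor:levine}
The kernel of $\Ctop\to\mathcal{AC}$ contains a $\Z^\infty$ direct summand of $\Ctop$, generated by strongly rationally slice knots.
\end{corollary}

Theorem~\ref{thm:summand} comes from a family of homomorphisms which exists for any companion knot that fails the Fox-Milnor condition.

\begin{theorem}\label{thm:main}
Let $J$ be a knot whose Alexander polynomial is not of the form $\pm t^k h(t)h(t^{-1})$ with $h\in\Z[t]$. For all but finitely many odd primes $p$, there is a homomorphism $\varphi_p\colon\Ctop\to\Z$ such that
\begin{enumerate}
\item $\varphi_p(J_{2,p})=1$ and $\varphi_p(T_{2,p})=0$,
\item $\varphi_p(K)=0$ whenever $p$ does not divide the determinant of $K$.
\end{enumerate}
If $J$ is the figure-eight knot, this holds for every odd prime $p\ne5$.
\end{theorem}

The proof starts from the sliceness obstruction of Casson-Gordon~\cite{CG}, in the form given by Kirk-Livingston~\cite{KL}. To each character on the homology of the double branched cover, we assign the parity of the exponent of one fixed irreducible factor in the twisted Alexander polynomial. For a slice knot, this $\Z/2\Z$-valued function vanishes on some metabolizer of the linking form.

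The new step is to extract an integer from this function without knowing the metabolizer. We pass to a reduced model of the linking form together with the function, and take the Fourier transform of the function. We then count the elements with a prescribed nonzero Fourier coefficient and self-linking $a\neq 0$, and subtract the corresponding count for $-a$. The count is additive because any metabolizer on which the function vanishes must match the elements of the first kind with those of the second (Proposition~\ref{prop:matching}).

\begin{remark}
Several ingredients come from earlier work. Hedden-Kirk-Livingston~\cite{HKL} studied linear combinations of $(2,p)$-cables and the knots $T_{2,p}$, and combined twisted Alexander polynomials with signatures to prove independence results for algebraic knots; see also \cite{CKP}. The cabling formula in Section~\ref{sec:cables} is a version of theirs and of Litherland's satellite formula~\cite{Litherland}, which Miller~\cite{Miller} used to show that many satellite operations are not homomorphisms. Proving infinite order by an analysis of all metabolizers appears in Livingston-Naik~\cite{LN}, and was done with twisted polynomials by Collins~\cite{Collins}. Taking a signed count in a minimal representative is an idea from Heegaard Floer theory \cite{HHL, DHST}.
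\end{remark}

Our knots can also be combined with those of Cha.

\begin{corollary}\label{cor:torsion}
Each of $\cC$ and $\Ctop$ has a direct summand isomorphic to $\Z^\infty\oplus(\Z/2\Z)^\infty$ generated by rationally slice knots.
\end{corollary}

Since our invariants are topological, they do not detect the knots of \cite{HKP}, and we leave the following open.

\begin{question}
Does $\cC$ have a $\Z^\infty$ direct summand generated by knots that are both topologically and rationally slice?
\end{question}

The rational balls that we use have $2$-torsion in their first homology. Thus we also do not answer the question, raised in \cite{HKPS}, of whether a non-slice knot can bound a disk in a $\Z/2\Z$-homology ball.

\section*{Organization}
Section~\ref{sec:background} sets up the twisted Alexander polynomial obstruction in the form that we need, and Section~\ref{sec:cables} computes it for $(2,p)$-cables. Section~\ref{sec:homs} constructs the homomorphisms and proves Theorem~\ref{thm:main}. Theorem~\ref{thm:summand} and the two corollaries are proved in Section~\ref{sec:summands}.

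\section{Background}\label{sec:background}

The material in this section is essentially contained in \cite{CG, KL}. We give proofs because we need characters of all $p$-power orders at once, over a single coefficient field. Throughout, $p$ is an odd prime. We use the standard facts that compact topological manifolds have the homotopy type of finite complexes and satisfy Poincar\'e-Lefschetz duality with local coefficients, and that locally flat disks in $4$-manifolds have normal bundles; see \cite{FQ, FNOP}.

A \emph{linking form} $(H,\lambda)$ is a finite abelian $p$-group $H$ with a nonsingular symmetric bilinear pairing $\lambda\colon H\times H\to\Z[1/p]/\Z$. For subgroups $A,B\subset H$, we have
\[ |A|\,|A^\perp|=|H|,\qquad A^{\perp\perp}=A,\qquad (A+B)^\perp=A^\perp\cap B^\perp,\qquad (A\cap B)^\perp=A^\perp+B^\perp. \]
A subgroup $A$ is \emph{isotropic} if $A\subset A^\perp$ and is a \emph{metabolizer} if $A=A^\perp$.

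Let $\Omega\subset\mathbb{C}^\times$ be the group of all roots of unity of $p$-power order. Set
\[ F=\Q(\Omega)\qquad\text{and}\qquad\Lambda=F[t^{\pm1}]. \]
The ring $\Lambda$ has an involution given by complex conjugation on $F$ and $\bar t=t^{-1}$.

\begin{definition}
A polynomial $\delta\in F[t]$ is \emph{admissible} if it is irreducible of degree at least two and $\bar\delta$ equals $\delta$ up to a unit of $\Lambda$.
\end{definition}

Fix an admissible $\delta$, and let $R$ be the localization of $\Lambda$ at the prime ideal $(\delta)$. This is a discrete valuation ring with involution; we write $\ord_\delta$ for its valuation. Let $Z$ be a compact manifold and let $\rho\colon H_1(Z)\to\Omega\times\langle t\rangle\subset R^\times$ be a homomorphism. If the twisted homology $H_*(Z;R_\rho)$ is torsion, we put
\[ m(Z,\rho)=\sum_i(-1)^{i+1}\len_R H_i(Z;R_\rho), \]
and similarly for pairs. This is the exponent of $\delta$ in the alternating product of the twisted Alexander polynomials of $(Z,\rho)$.

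\begin{lemma}\label{lem:acyclic}
Suppose that $Z$ is connected and aspherical, and that $\pi_1(Z)$ has a central element $h$ with $\rho(h)=\omega t$ or $\rho(h)=\omega t^p$ for some $\omega\in\Omega$. Then $H_*(Z;R_\rho)=0$.
\end{lemma}

\begin{proof}
A central element acts trivially on group homology with any coefficients \cite[Section III.8]{Brown}, so $\rho(h)-1$ annihilates $H_*(Z;R_\rho)$. The polynomial $\rho(h)-1$ is a product of linear factors over $F$. Since $\deg\delta\geq2$, it is a unit of $R$.
\end{proof}

\begin{lemma}\label{lem:torsion}
Let $Z$ be a compact manifold with the integral homology of $S^1$, and let $Z'$ be its connected double cover. Let $\epsilon\colon H_1(Z')\to\Z$ be one half of the map $H_1(Z')\to H_1(Z)\cong\Z$. For any $\chi\colon H_1(Z')\to\Omega$, the homology $H_*(Z';R_\rho)$ with $\rho=\chi t^\epsilon$ is torsion.
\end{lemma}

\begin{proof}
Replace $Z$ by a homotopy equivalent finite complex. Let $Z_\infty$ be its infinite cyclic cover, with deck group generated by $s$. By the Milnor exact sequence, $s-1$ is surjective on $H_i(Z_\infty;\F_p)$ for $i\ge1$. These are finitely generated $\F_p[s^{\pm1}]$-modules, so they are torsion, and $H_*(Z_\infty;\F_p)$ is finite-dimensional. Hence the complex $C_*(Z';\F_p(t))$, twisted by $t^\epsilon$, is acyclic.

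The image of $\chi$ is generated by some $\omega\in\Omega$. The chain complex of $Z'$ twisted by $\rho$ is defined over $\Z[\omega][t^{\pm1}]$, and the ring homomorphism $\Z[\omega][t^{\pm1}]\to\F_p(t)$ with $\omega\mapsto1$ and $t\mapsto t$ carries it to the acyclic complex above. A minor with nonzero image is nonzero. So the ranks of the differentials over $F(t)$ are at least their ranks over $\F_p(t)$, and the complex is acyclic over $F(t)$.
\end{proof}

Now let $K$ be an oriented knot. Let $\Sigma_K$ be its double branched cover and $Y_K\subset\Sigma_K$ the double cover of its exterior. Let $\epsilon\colon H_1(Y_K)\to\Z$ send a loop to half the linking number of its projection with $K$. Write $\lambda_K$ for the linking pairing on $H_1(\Sigma_K)$ and $H_K$ for the $p$-primary part of $H_1(\Sigma_K)$. Each $x\in H_K$ gives a character
\[ \chi_x\colon H_1(\Sigma_K)\to\Omega,\qquad \chi_x(y)=\exp\bigl(2\pi i\,\lambda_K(x,y)\bigr), \]
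and hence a homomorphism $\rho_x=\chi_xt^\epsilon$ on $H_1(Y_K)$. Note that $\rho_x$ sends a meridian of the branch set in $\Sigma_K$ to $t$. By Lemma~\ref{lem:torsion}, we may define
\[ f_K\colon H_K\to\F_2,\qquad f_K(x)=m(Y_K,\rho_x)\bmod 2. \]
This function depends on $p$ and $\delta$, which we omit from the notation.

\begin{proposition}\label{prop:properties}
The functions $f_K$ have the following properties.
\begin{enumerate}
\item $f_K(-x)=f_K(x)$ for all $x\in H_K$.
\item Under the orthogonal splitting $H_{K\#K'}=H_K\oplus H_{K'}$, we have
\[ f_{K\#K'}(x,x')=f_K(x)+f_{K'}(x'). \]
\item If $K$ bounds a locally flat disk in $B^4$, then $f_K$ vanishes on some metabolizer of $(H_K,\lambda_K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The deck transformation $\tau$ acts as $-1$ on $H_1(\Sigma_K)$, since $1+\tau_*$ factors through $H_1(S^3)$. It preserves $Y_K$ and $\epsilon$. Thus $\rho_x\circ\tau_*=\rho_{-x}$, which proves (1).

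The space $Y_{K\#K'}$ is the union of $Y_K$ and $Y_{K'}$ along an annulus whose core is a meridian of the branch set, and $\rho_{(x,x')}$ restricts to $\rho_x$ and $\rho_{x'}$ on the two pieces. The annulus is acyclic by Lemma~\ref{lem:acyclic}, so (2) follows from the Mayer-Vietoris sequence.

For (3), let $D$ be the disk and $Z$ its exterior, which is a homology circle. Let $Z'$ be the double cover of $Z$, and let $V=Z'\cup(D\times D^2)$ be the double cover of $B^4$ branched over $D$. Recall from \cite{CG} that $V$ is a rational homology ball, and that consequently
\[ Q=\ker\bigl(H_1(\Sigma_K)\to H_1(V)\bigr) \]
is its own annihilator under $\lambda_K$. Hence $P=Q\cap H_K$ is a metabolizer of $H_K$.

Let $x\in P$. Then $\chi_x$ is trivial on $Q$, and since $\Omega$ is divisible, it extends to a character $\chi\colon H_1(V)\to\Omega$. The homomorphism $\rho=\chi t^\epsilon$ on $H_1(Z')$ extends $\rho_x$, and $H_*(Z';R_\rho)$ is torsion by Lemma~\ref{lem:torsion}. Since $\bar\rho=\rho^{-1}$, duality and the universal coefficient theorem give
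\[ H_i(Z',\partial Z';R_\rho)\cong\overline{\operatorname{Ext}^1_R\bigl(H_{3-i}(Z';R_\rho),R\bigr)}, \]
where the bar means that the module structure is twisted by the involution of $R$. This module has the same length as $H_{3-i}(Z';R_\rho)$. Therefore $m(Z',\partial Z',\rho)=-m(Z',\rho)$, and the exact sequence of the pair gives
\[ m(\partial Z',\rho)=m(Z',\rho)-m(Z',\partial Z',\rho)=2\,m(Z',\rho). \]
Finally, $\partial Z'=Y_K\cup(D\times S^1)$, and $\rho$ takes the value $t$ on the $S^1$ factor. By Lemma~\ref{lem:acyclic}, the solid torus $D\times S^1$ and its boundary are acyclic. So $m(Y_K,\rho_x)=m(\partial Z',\rho)$ is even.
\end{proof}

\section{Twisted Alexander polynomials of $(2,p)$-cables}\label{sec:cables}

In this section we compute $f_K$ when $K$ is a $(2,p)$-cable, and then choose $\delta$ to make the answer as simple as possible. The following formula should be compared with \cite{Litherland, HKL}.

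\begin{proposition}\label{prop:cable}
Let $J$ be a knot and $K=J_{2,p}$. Then $H_K\cong\Z/p\Z$ has a generator $\eta$ such that, for every admissible $\delta$ and every $x\in H_K$,
\[ m(Y_K,\rho_x)=\ord_\delta\bigl(\Delta_J(\omega t)\,\Delta_J(\omega^{-1}t)\bigr),\qquad\text{where }\omega=\chi_x(\eta). \]
\end{proposition}

\begin{proof}
Write $S^3=N\cup X$, where $X$ is the exterior of $J$ and $N$ is a solid torus containing $K$ as a closed $2$-braid. A meridian of $J$ links $K$ twice, so the preimage of $X$ in $\Sigma_K$ consists of two copies $X_0$ and $X_1$ of $X$. Their meridians $\eta_0$ and $\eta_1$ satisfy $\epsilon(\eta_0)=\epsilon(\eta_1)=1$.

The preimage $N'$ of $N$ fibers over the circle. Its fiber is the double cover of a disk branched at two points, which is an annulus with oriented boundary $\eta_0+\eta_1$. Thus $\eta_1=-\eta_0$ in $H_1(N')$, and $H_1(N')$ is generated by $\eta_0$ and the longitude of $X_0$. The longitude is null-homologous in $X_0$, so by the Mayer-Vietoris sequence $H_1(\Sigma_K)$ is generated by $\eta=\eta_0$. Its order is
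\[ |\Delta_K(-1)|=|\Delta_J(1)\,\Delta_{T_{2,p}}(-1)|=p. \]

Let $C$ be the exterior of $K$ in $N$, and let $C'\subset Y_K$ be its double cover, so that $Y_K=X_0\cup C'\cup X_1$. The cable space $C$ is aspherical and is Seifert fibered over an annulus. A regular fiber $h$ is central in $\pi_1(C)$. It is a parallel copy of $K$ on the cabling torus, and so has linking number $2p$ with $K$. Hence $h$ lies in $\pi_1(C')$ and $\epsilon(h)=p$. By Lemma~\ref{lem:acyclic}, the space $C'$ is acyclic. The same lemma, applied to the elements $\eta_i$, shows that the tori $\partial X_i$ are acyclic. It follows that
\[ H_*(Y_K;R_{\rho_x})\cong H_*(X_0;R_{\rho_x})\oplus H_*(X_1;R_{\rho_x}). \]

The restriction of $\rho_x$ to $X_i$ is determined by $\rho_x(\eta_0)=\omega t$ and $\rho_x(\eta_1)=\omega^{-1}t$. So the homology of $X_i$ is obtained from the ordinary Alexander modules $H_*(X;\Lambda)$ by substituting $\omega^{\pm1}t$ for $t$ and localizing. These modules have order $t-1$ in degree zero and $\Delta_J(t)$ in degree one, and vanish in the other degrees. The formula follows.
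\end{proof}

For the rest of this section, let $J$ satisfy the hypothesis of Theorem~\ref{thm:main}. Call $g\in\Z[t]$ \emph{symmetric} if $g(t^{-1})=\pm t^kg(t)$ for some $k$. The non-symmetric irreducible factors of $\Delta_J$ occur in pairs $g(t),g(t^{-1})$ with equal exponents. Hence $\Delta_J$ has a symmetric irreducible factor $g$ with odd exponent, and we fix one. It has degree at least two, because $\Delta_J(1)=\pm1$ and $\Delta_J(-1)\neq0$.

\begin{definition}
An odd prime $p$ is \emph{good} for $(J,g)$ if
\begin{enumerate}
\item $g$ is irreducible over $F=\Q(\Omega)$, and
\item no quotient of two roots of $\Delta_J$ lies in $\Omega\smallsetminus\{1\}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
All but finitely many odd primes are good. For the figure-eight knot, with $g=t^2-3t+1$, every odd prime $p\neq5$ is good.
\end{lemma}

\begin{proof}
Let $L$ be the splitting field of $g$. Every number field in $F$ other than $\Q$ is ramified at $p$. So if $p$ is unramified in $L$, then $L\cap F=\Q$. In that case $\operatorname{Gal}(LF/F)\cong\operatorname{Gal}(L/\Q)$ acts transitively on the roots of $g$, and (1) holds. There are finitely many quotients of roots of $\Delta_J$, and each violates (2) for at most one prime.

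For the figure-eight knot, $L=\Q(\sqrt5)$ is ramified only at $5$, and both roots of $\Delta_E=g$ are positive real numbers.
\end{proof}

\begin{lemma}\label{lem:cablefunction}
Let $p$ be good, let $\zeta=\exp(2\pi i/p)$, and let $\delta(t)=g(\zeta t)$. Then $\delta$ is admissible, $f_{T_{2,p}}=0$, and for $K=J_{2,p}$ we have
\[ f_K(x)=\begin{cases}1&\text{if }\lambda_K(x,\eta)=\pm1/p,\\ 0&\text{otherwise.}\end{cases} \]
\end{lemma}

\begin{proof}
The substitution $t\mapsto\zeta t$ is an automorphism of $\Lambda$ that commutes with the involution. Since $g$ is admissible, so is $\delta$. Applying Proposition~\ref{prop:cable} to the unknot gives $f_{T_{2,p}}=0$.

Let $\omega\in\Omega$ and let $z$ be a root of $g$. If $\delta$ divides $\Delta_J(\omega t)$, then $\omega\zeta^{-1}z$ is a root of $\Delta_J$, and so $\omega=\zeta$ because $p$ is good. On the other hand, $\ord_\delta\Delta_J(\zeta t)$ is the exponent of $g$ in $\Delta_J$, which is odd. Since $\zeta\neq\zeta^{-1}$, Proposition~\ref{prop:cable} shows that $f_K(x)=1$ exactly when $\chi_x(\eta)=\zeta^{\pm1}$.
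\end{proof}

\section{Decorated linking forms and concordance homomorphisms}\label{sec:homs}

We now turn the obstruction of Proposition~\ref{prop:properties} into integer-valued homomorphisms and prove Theorem~\ref{thm:main}. The construction is purely algebraic. Let $\Bbbk$ be an algebraically closed field of characteristic different from $p$, and fix an injective homomorphism
\[ e\colon\Z[1/p]/\Z\to\Bbbk^\times. \]
In the application, $\Bbbk$ will be the algebraic closure of $\F_2$.

\begin{definition}
A \emph{decorated form} is a triple $\cH=(H,\lambda,f)$, where $(H,\lambda)$ is a linking form and $f\colon H\to\Bbbk$ is any function with $f(-x)=f(x)$. It is \emph{null} if $f$ vanishes on some metabolizer. We define
\[ -\cH=(H,-\lambda,-f)\qquad\text{and}\qquad\cH_1\oplus\cH_2=(H_1\oplus H_2,\lambda_1\oplus\lambda_2,f_1\oplus f_2), \]
where $(f_1\oplus f_2)(x,y)=f_1(x)+f_2(y)$. We write $\cH_1\sim\cH_2$ if $\cH_1\oplus-\cH_2$ is null.
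\end{definition}

\begin{lemma}\label{lem:group}
The relation $\sim$ is an equivalence relation. The equivalence classes form an abelian group $\fW_p$ under $\oplus$, and $[\cH]=0$ if and only if $\cH$ is null.
\end{lemma}

\begin{proof}
The diagonal shows that $\cH\sim\cH$. Symmetry and compatibility with $\oplus$ are clear. For transitivity, let $P\subset H_1\oplus H_2$ and $Q\subset H_2\oplus H_3$ be metabolizers that exhibit $\cH_1\sim\cH_2$ and $\cH_2\sim\cH_3$. Then $L=P\oplus Q$ is a metabolizer of
\[ (H_1\oplus H_2\oplus H_2\oplus H_3,\ \lambda_1\oplus-\lambda_2\oplus\lambda_2\oplus-\lambda_3). \]
The subgroup $N=\{(0,y,y,0)\}$ is isotropic, with $N^\perp=\{(x,y,y,z)\}$. Thus $N^\perp/N$ is $H_1\oplus H_3$ with the form $\lambda_1\oplus-\lambda_3$. Put $L'=(L\cap N^\perp)+N$. Since $N\subset N^\perp$, we have
\[ (L')^\perp=(L+N)\cap N^\perp=L', \]
so $L'/N$ is a metabolizer of $N^\perp/N$. For each $(x,z)\in L'/N$ there is a $y$ with $(x,y)\in P$ and $(y,z)\in Q$, and hence $f_1(x)=f_2(y)=f_3(z)$. This shows that $\cH_1\sim\cH_3$.

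The identity is the class of the zero group with the zero function, and the inverse of $[\cH]$ is $[-\cH]$. The last assertion is then the definition of $\sim$.
\end{proof}

\begin{definition}
A decorated form $(H,\lambda,f)$ is \emph{reduced} if there is no nonzero isotropic subgroup $N\subset H$ such that
\begin{equation}\label{eq:descends}
f(x+n)=f(x)\qquad\text{for all }x\in N^\perp\text{ and }n\in N.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:reducedexists}
Every class in $\fW_p$ has a reduced representative.
\end{lemma}

\begin{proof}
Choose a representative $\cH=(H,\lambda,f)$ with $|H|$ minimal, and let $N$ be an isotropic subgroup satisfying \eqref{eq:descends}. Then $\lambda$ and $f$ induce a decorated form $\cH'$ on $H'=N^\perp/N$. The subgroup
\[ P=\{(x,x+N)\mid x\in N^\perp\}\subset H\oplus H' \]
is isotropic in $\cH\oplus-\cH'$, and $|P|^2=|N^\perp|^2=|H|\,|H'|$. So $P$ is a metabolizer, and it exhibits $\cH\sim\cH'$. By minimality, $N=0$.
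\end{proof}

A sum of reduced forms need not be reduced. What we use is that a metabolizer as in the definition of a null form cannot meet a reduced summand.

\begin{lemma}\label{lem:disjoint}
Let $\cH=(H,\lambda,f)$ be reduced and let $\cH'=(H',\lambda',f')$ be any decorated form. If $f\oplus f'$ vanishes on a metabolizer $P\subset H\oplus H'$, then $P\cap(H\oplus0)=0$.
\end{lemma}

\begin{proof}
Let $N=\{n\in H\mid(n,0)\in P\}$, which is isotropic, and let $A$ be the projection of $P$ to $H$. An element $n\in H$ is orthogonal to $A$ exactly when $(n,0)\in P^\perp=P$. Thus $A^\perp=N$, and $A=N^\perp$. Given $x\in N^\perp$ and $n\in N$, we can therefore choose $y$ with $(x,y)\in P$. Then $(x+n,y)\in P$ as well, so
\[ f(x+n)=-f'(y)=f(x). \]
Since $\cH$ is reduced, $N=0$.
\end{proof}

Let $\cH=(H,\lambda,f)$ be a decorated form. The functions $x\mapsto e(\lambda(u,x))$, for $u\in H$, are $|H|$ distinct characters of $H$. Hence they form a basis for the $\Bbbk$-valued functions on $H$, and we have the Fourier expansion
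\begin{equation}\label{eq:fourier}
f(x)=\sum_{u\in H}\hat f(u)\,e(\lambda(u,x)),\qquad \hat f(u)=\frac1{|H|}\sum_{x\in H}f(x)\,e(-\lambda(u,x)).
\end{equation}
For nonzero elements $a\in\Z[1/p]/\Z$ and $c\in\Bbbk$, define
\[ S_{a,c}(\cH)=\{u\in H\mid\lambda(u,u)=a\text{ and }\hat f(u)=c\}. \]
Since $f$ is even, so is $\hat f$. Thus $u\mapsto-u$ preserves $S_{a,c}(\cH)$. It has no fixed points there, as $|H|$ is odd and $a\neq0$, so $|S_{a,c}(\cH)|$ is even. The Fourier transform of $-f$ with respect to $-\lambda$ is $-\hat f$, and so
\begin{equation}\label{eq:minus}
S_{a,c}(-\cH)=S_{-a,-c}(\cH).
\end{equation}

The following proposition is the key step of the paper.

\begin{proposition}\label{prop:matching}
Let $\cH_1,\dots,\cH_n$ be reduced decorated forms whose sum is null. Then for all nonzero $a$ and $c$,
\[ \sum_{i=1}^n|S_{a,c}(\cH_i)|=\sum_{i=1}^n|S_{-a,-c}(\cH_i)|. \]
\end{proposition}

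\begin{proof}
Write $\cH_i=(H_i,\lambda_i,f_i)$, and let $(H,\lambda,f)$ be the sum. We regard the $H_i$ as mutually orthogonal subgroups of $H$. Let $P\subset H$ be a metabolizer on which $f$ vanishes. By \eqref{eq:fourier},
\[ \sum_{i=1}^n\sum_{u\in H_i}\hat f_i(u)\,e(\lambda(u,x))=0\qquad\text{for all }x\in P. \]
Two elements $u,v\in H$ define the same character of $P$ if and only if $u-v\in P^\perp=P$. Distinct characters of $P$ are linearly independent over $\Bbbk$. So for every coset $C$ of $P$ in $H$, we have
\begin{equation}\label{eq:coset}
\sum_{i=1}^n\ \sum_{u\in H_i\cap C}\hat f_i(u)=0.
\end{equation}
By Lemma~\ref{lem:disjoint}, $P\cap H_i=0$, so each set $H_i\cap C$ has at most one element.

Let $u\in S_{a,c}(\cH_i)$ and take $C=u+P$. The index $i$ contributes $c\neq0$ to \eqref{eq:coset}, so there are an index $j\neq i$ and an element $v\in H_j\cap C$. We claim that $C$ meets no third summand. Indeed, suppose that $w\in H_l\cap C$ with $l\neq i,j$. Then $u-v$ and $u-w$ lie in $P$, while $u$, $v$, and $w$ are mutually orthogonal. Hence
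\[ 0=\lambda(u-v,u-w)=\lambda(u,u)=a, \]
which is a contradiction.

Thus $(j,v)$ is uniquely determined by $(i,u)$, and \eqref{eq:coset} reads $\hat f_j(v)=-c$. Moreover,
\[ 0=\lambda(u-v,u-v)=a+\lambda_j(v,v), \]
so $v\in S_{-a,-c}(\cH_j)$. We have defined a map
\[ \coprod_i S_{a,c}(\cH_i)\to\coprod_j S_{-a,-c}(\cH_j),\qquad(i,u)\mapsto(j,v). \]
Since $v+P=u+P$, the same construction with $(-a,-c)$ in place of $(a,c)$ gives its inverse.
\end{proof}

\begin{proposition}\label{prop:hom}
For all nonzero $a$ and $c$, there is a homomorphism $\varphi_{a,c}\colon\fW_p\to\Z$ such that, whenever $\cH$ is reduced,
\[ \varphi_{a,c}([\cH])=\tfrac12\bigl(|S_{a,c}(\cH)|-|S_{-a,-c}(\cH)|\bigr). \]
\end{proposition}

\begin{proof}
For reduced $\cH$, let $\nu(\cH)$ denote the right-hand side, which is an integer. The form $-\cH$ is also reduced, and $\nu(-\cH)=-\nu(\cH)$ by \eqref{eq:minus}. If $\cH_1\sim\cH_2$ are both reduced, then Proposition~\ref{prop:matching} applied to $\cH_1,-\cH_2$ gives $\nu(\cH_1)=\nu(\cH_2)$. Together with Lemma~\ref{lem:reducedexists}, this shows that $\varphi_{a,c}$ is well defined.

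Now let $\cH_1$ and $\cH_2$ be any reduced forms, and let $\cH_3$ be a reduced representative of $[\cH_1]+[\cH_2]$. Proposition~\ref{prop:matching} applied to $\cH_1,\cH_2,-\cH_3$ gives $\nu(\cH_3)=\nu(\cH_1)+\nu(\cH_2)$.
\end{proof}

It remains to evaluate these homomorphisms on cables.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $g$ as in Section~\ref{sec:cables}. By Lemma~\ref{lem:good}, it suffices to construct $\varphi_p$ for each good prime $p$. Let $\delta$ be as in Lemma~\ref{lem:cablefunction}, and let $\Bbbk$ be the algebraic closure of $\F_2$.

By Proposition~\ref{prop:properties}, every knot $K$ has a decorated form $\cH_K=(H_K,\lambda_K,f_K)$, whose class in $\fW_p$ is additive under connected sum and vanishes if $K$ is topologically slice. If $K$ and $K'$ are topologically concordant, then $K\#-K'$ and $K'\#-K'$ are both topologically slice, so $[\cH_K]=-[\cH_{-K'}]=[\cH_{K'}]$. We obtain a homomorphism
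\[ \Ctop\to\fW_p,\qquad[K]\mapsto[\cH_K]. \]

Let $\cH=(H,\lambda,f)$ be the decorated form of $J_{2,p}$, and let $\eta$ be the generator of $H\cong\Z/p\Z$ from Proposition~\ref{prop:cable}. Set
\[ a=\lambda(\eta,\eta),\qquad\xi=e(1/p),\qquad c=\xi+\xi^{-1}. \]
Then $a\neq0$ because $\lambda$ is nonsingular, and $c\neq0$ because $\xi^2\neq1$ and $\Bbbk$ has characteristic two. Define
\[ \varphi_p(K)=\varphi_{a,c}([\cH_K]). \]

A linking form on $\Z/p\Z$ has no nonzero isotropic subgroup, so $\cH$ and $\cH_{T_{2,p}}$ are reduced. Since $f_{T_{2,p}}=0$, all of its Fourier coefficients vanish, and $\varphi_p(T_{2,p})=0$.

By Lemma~\ref{lem:cablefunction}, the function $f$ takes the value $1$ at the two elements $x$ with $\lambda(x,\eta)=\pm1/p$ and vanishes elsewhere. Since $|H|=p$ equals $1$ in $\Bbbk$, equation \eqref{eq:fourier} gives
\[ \hat f(j\eta)=\xi^j+\xi^{-j},\qquad\text{and hence}\qquad\hat f(j\eta)-c=\xi^{-j}(\xi^j-\xi)(\xi^j-\xi^{-1}). \]
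Thus $\hat f$ takes the value $c=-c$ exactly at $\eta$ and $-\eta$. Both have self-linking $a$, and $a\neq-a$ because $p$ is odd. Therefore
\[ S_{a,c}(\cH)=\{\eta,-\eta\}\qquad\text{and}\qquad S_{-a,-c}(\cH)=\varnothing, \]
so that $\varphi_p(J_{2,p})=1$. This proves (1).

If $p$ does not divide the determinant of $K$, then $H_K=0$. So $\cH_K$ is reduced and has no element of self-linking $\pm a$. This proves (2).
\end{proof}

\section{Summands and cables of the figure-eight knot}\label{sec:summands}

In this section we apply Theorem~\ref{thm:main} to the knots $K_p=E_{2,p}\#-T_{2,p}$. The geometric input is Kawauchi's theorem~\cite{Kawauchi} (see also \cite[Section 1]{KP}): the figure-eight knot bounds a smooth disk $D$ in a rational homology ball $W$, and its meridian represents twice a generator of $H_1(W\smallsetminus D)/\text{torsion}\cong\Z$. The next lemma is the usual satellite argument; the case of $(2n,1)$-cables is in \cite{KP}.

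\begin{lemma}\label{lem:rationallyslice}
Each $K_p$ is strongly rationally slice.
\end{lemma}

\begin{proof}
Let $D\times D^2$ be a tubular neighborhood of $D$, and let $Z$ be the exterior of $D$. The induced push-off of $E$ bounds a disk in $Z$, and the meridian of $E$ has infinite order in $H_1(Z)$. So this push-off is the Seifert longitude.

The knot $K_p$ is the satellite of $E$ whose pattern is the $(2,p)$-cable pattern with a local knot $-T_{2,p}$ tied in it. Place it in the solid torus $\partial D\times D^2$. Viewed in the boundary of the $4$-ball $D\times D^2$, the same curve is the slice knot $T_{2,p}\#-T_{2,p}$. It therefore bounds a smooth disk $D_p\subset D\times D^2\subset W$.

The exterior of $D_p$ in $W$ is the union of $Z$ and the exterior of $D_p$ in $D\times D^2$, glued along $D\times S^1$. The first homology of the second piece is generated by the meridian $\mu$ of $K_p$. Since the pattern has winding number two, the meridian of $D$ is homologous to $2\mu$. Hence the first homology of the union is generated by torsion classes, by $\mu$, and by a class $s$ such that $2s-2\mu$ is torsion. Then $s-\mu$ is torsion, so $\mu$ generates the quotient by torsion.
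\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:summand}]
Let $\mathcal{P}$ be the set of odd primes other than $5$. For $p\in\mathcal{P}$, let $\varphi_p$ be the homomorphism given by Theorem~\ref{thm:main} for $J=E$. By part (2) of that theorem, only finitely many $\varphi_p$ are nonzero on any given knot, so they define a homomorphism
\[ \Phi=(\varphi_p)_{p\in\mathcal{P}}\colon\Ctop\to\bigoplus_{p\in\mathcal{P}}\Z. \]
Part (1) gives $\varphi_p(K_p)=1$. The determinant of $K_q$ is $q^2$, so part (2) gives $\varphi_p(K_q)=0$ for $q\neq p$.

Let $\sigma\colon\bigoplus_{p\in\mathcal{P}}\Z\to\cC$ send the basis element indexed by $p$ to $[K_p]$. We have shown that the composition
\[ \bigoplus_{p\in\mathcal{P}}\Z\xrightarrow{\ \sigma\ }\cC\longrightarrow\Ctop\xrightarrow{\ \Phi\ }\bigoplus_{p\in\mathcal{P}}\Z \]
is the identity. Hence the knots $K_p$ form a basis for a direct summand of $\cC$, and also for a direct summand of $\Ctop$. By Lemma~\ref{lem:rationallyslice}, these summands lie in $\ker\psi$ and $\ker\psitop$, respectively. Restricting the retractions shows that they are direct summands of these kernels as well.
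\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:levine}]
Strongly rationally slice knots are algebraically slice; see \cite[Section 1]{KP}. By Lemma~\ref{lem:rationallyslice}, the summand of $\Ctop$ generated by the knots $K_p$ therefore lies in the kernel of $\Ctop\to\mathcal{AC}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
The proof of \cite[Theorem 4.16]{Cha} gives rationally slice knots $A_n$, for $n\geq1$, which have order two in $\cC$ and Alexander polynomials
\[ g_n(t)=n^2t^2-(2n^2+1)t+n^2. \]
These polynomials are symmetric and distinct, and they are irreducible because $4n^2+1$ is not a square. By the Fox-Milnor condition, the exponents of the $g_n$ in the Alexander polynomial, taken modulo two, define a homomorphism $\Theta\colon\Ctop\to\bigoplus_{n\geq1}\Z/2\Z$. It sends the knots $A_n$ to the standard basis.

We have $\Phi(A_n)=0$ because $A_n$ has finite order. We have $\Theta(K_p)=0$ because, up to a unit,
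\[ \Delta_{K_p}(t)=(t^2-t-1)(t^2+t-1)\,\Delta_{T_{2,p}}(t)^2. \]
So the map $\Z^\infty\oplus(\Z/2\Z)^\infty\to\cC\to\Ctop$ defined by the knots $K_p$ and $A_n$ has $(\Phi,\Theta)$ as a left inverse, and the result follows.
\end{proof}

\end{document}
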